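\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[a4paper,text={140mm,240mm},centering,headsep=5mm,footskip=10mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{thm}{section} \numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\KH}{{KH}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\alb}{{\rm alb}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Spec}{{\rm Spec\,}}
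\newcommand{\cdh}{{\rm cdh}}
\newcommand{\mot}{{\rm mot}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\ord}{{\rm ord}}

\begin{document}

\title[Zero-cycles on singular varieties]{Zero-cycles on singular varieties over the algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over $\overline\Q$ the Albanese kernel of a singular projective variety injects into homotopy $K$-theory, and so does the Chow group of zero-cycles of a singular affine variety of dimension at least two. This proves the Bloch--Beilinson conjecture for graded rings in every dimension, with no condition on the singularities. For arbitrary projective varieties, and for cycles with modulus, it reduces the conjecture to statements about smooth varieties.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $k=\overline\Q$. A variety will be a reduced quasi-projective $k$-scheme of pure dimension. For a variety $X$ of dimension $d\ge1$ let $\CH^d(X)$ be the Chow group of zero-cycles of Levine and Weibel \cite{LW}. If $X$ is projective, let $T(X)\subset\CH^d(X)$ be the kernel of the Albanese map of Esnault, Srinivas and Viehweg \cite{ESV}. For smooth $X$ the property below is conjectured by Bloch and Beilinson, see \cite{Bei}. For singular $X$ the problem was taken up by Krishna and Srinivas \cite{KS}, \cite{KS2}.

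\medskip

${\bf (BB)}_X$:\quad If $X$ is projective, then $T(X)=0$. If $X$ is affine and $d\ge2$, then $\CH^d(X)=0$.

\begin{rmk}\label{int.known}
Krishna and Srinivas proved ${\bf (BB)}_X$ for the spectrum of a normal graded domain of dimension two \cite{KS}. This is an arithmetic fact: over $\CC$ the cone $x^4+y^4+z^4=0$ has non-zero Chow group \cite{Sr}. In higher dimension the earlier results known to us treat cones with an isolated singularity, under further hypotheses on the cone or on its base, see \cite{KS2}, \cite{Kr1}, \cite{Mo}.
\end{rmk}

A regular closed point of $X$ has a class in $K_0(X)$, hence in Weibel's homotopy $K$-theory. This defines
\begin{equation}\label{int.kappa}
\kappa:\CH^d(X)\to\KH_0(X)_\Q .
\end{equation}
The target is homotopy invariant and satisfies descent for resolutions of singularities. The source does neither. We prove that the difference is invisible to ${\bf (BB)}_X$.

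\begin{thm}\label{main.thm}
Let $X$ be a variety of dimension $d$ over $k=\overline\Q$.
\begin{itemize}
\item[(i)] If $X$ is affine and $d\ge2$, then $\kappa$ is injective.
\item[(ii)] If $X$ is projective, then $\kappa$ is injective on $T(X)$.
\end{itemize}
\end{thm}

Part (i) settles the graded case. The ring need not be normal, Cohen--Macaulay or generated in degree one, and its singular locus is arbitrary.

\begin{cor}\label{int.graded}
Let $A=\bigoplus_{n\ge0}A_n$ be a reduced, finitely generated graded $\overline\Q$-algebra of pure dimension $d\ge2$ with $\dim A_0<d$. Then
\[
\CH^d(\Spec A)=0 .
\]
Every finitely generated projective $A$-module of rank $d$ has a free direct summand of rank one, and every maximal ideal at which $A$ is regular is generated by $d$ elements.
\end{cor}

The proof starts from the description of the fibre of $K\to\KH$ by differential forms over $\Q$. It is due to Corti\~nas, Haesemeyer, Schlichting and Weibel \cite{CHSW}, \cite{CHW}, and was applied to graded rings in \cite{CHWW}. We use the motivic form given by Elmanto and Morrow \cite{EM}. As in \cite{KS}, the ground field enters first through $\Omega^1_{k/\Q}=0$. In Section~\ref{sec.forms} we bound the kernel of $\kappa$ by a $k$-vector space $\fu(X)$, which vanishes in the affine case. In Section~\ref{sec.alb} we show that for projective $X$ it has the dimension of the unipotent part of the Albanese variety. A count of dimensions over number fields then identifies the kernel with that unipotent part.

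\medskip

Theorem~\ref{main.thm}(ii) allows us to pass to a resolution. For a smooth, connected, projective variety $W$ of dimension $e$ set
\[
SK_1(W)=\CH^{e+1}(W,1)_\Q,\qquad V(W)=\ker[SK_1(W)\to k^\times\otimes\Q].
\]
The following is the form over $\overline\Q$ of a conjecture of Bloch on curves over number fields \cite{Bl}.

\begin{conj}[Bloch]\label{int.bloch}
$V(C)=0$ for every smooth, connected, projective curve $C/k$.
\end{conj}

The group $V(W)$ is spanned by products of zero-cycles of degree zero with constants. So it vanishes if $\CH_0(W)_\Q=\Q$, and it vanishes for all $W$ if Conjecture~\ref{int.bloch} holds.

\begin{thm}\label{main.res}
Let $X$ be a projective variety with singular locus $Z$. Let $Y\to X$ be a projective resolution which is an isomorphism outside $Z$ and such that the inverse image of $Z$ is a strict normal crossing divisor $E=\bigcup_{i\in I}E_i$. Then $T(X)\to T(Y)$ is injective in each of the following cases:
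\begin{itemize}
\item[(a)] $V(E_i)=0$ for all $i$,
\item[(b)] $Z$ has codimension at least $3$ and $T(E_i)=0$ for all $i$.
\end{itemize}
\end{thm}

For example, ${\bf (BB)}_X$ holds if the components of $Y$ and of $E$ are rationally connected, whatever the scheme structure of the singularities. Related comparisons with a resolution, in which $SK_1$ of the exceptional divisor also appears, are in \cite{KS} and \cite{Kr2}. Theorem~\ref{main.res} is proved in Section~\ref{sec.sus}, and Section~\ref{sec.mod} draws the consequences for cycles with modulus. In Appendix~\ref{sec.equiv} we deduce:

\begin{cor}\label{int.equiv}
The following are equivalent:
\begin{itemize}
\item[(i)] ${\bf (BB)}_X$ holds for all projective varieties,
\item[(ii)] ${\bf (BB)}_X$ holds for all smooth projective varieties, and Conjecture~\ref{int.bloch} holds.
\end{itemize}
For projective varieties which are regular in codimension two, ${\bf (BB)}_X$ follows from the smooth case alone.
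\end{cor}

\begin{rmk}
Theorem~\ref{main.thm} and Corollary~\ref{int.graded} are unconditional. We prove no new case of ${\bf (BB)}_X$ for smooth projective $X$, and no new case of Conjecture~\ref{int.bloch}.
\end{rmk}

\section{Homotopy $K$-theory and differential forms}\label{sec.forms}

\noindent
All differential forms are taken over $\Q$. Since $k$ is algebraic over $\Q$, they are also the forms over $k$. For a scheme $X$ of finite type over $k$ write $\widehat{L\Omega}$ for the Hodge-completed derived de Rham complex and $L\Omega^{<j}$ for its quotient by the $j$-th step of the Hodge filtration. Set
\[
Q_j(X)={\rm cone}\big[R\Gamma(X,L\Omega^{<j})\to R\Gamma_\cdh(X,\Omega^{<j})\big].
\]
Let $H^*_\mot$ be the motivic cohomology of \cite{EM} and $H^*_\A$ its $\A^1$-invariant version, which is cdh-motivic cohomology. Recall that $H^i_\A(X,\Q(j))=0$ for $i>j+\dim X$. We need the following known results.

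\begin{thm}\label{forms.known}\mbox{}
\begin{itemize}
\item[(i)] The map $K_0(X)_\Q\to\KH_0(X)_\Q$ is the direct sum over $j\ge0$ of the maps
\[
H^{2j}_\mot(X,\Q(j))\to H^{2j}_\A(X,\Q(j)),
\]
and the source of the $j$-th map is the Adams eigenspace of weight $j$.
\item[(ii)] There is an exact sequence, natural in the $\Q$-scheme $X$,
\[
H^{2j-2}(Q_j(X))\to H^{2j}_\mot(X,\Q(j))\to H^{2j}_\A(X,\Q(j)).
\]
\item[(iii)] The map $R\Gamma(X,\widehat{L\Omega})\to R\Gamma_\cdh(X,\Omega^\bullet)$ is a quasi-isomorphism.
\end{itemize}
\end{thm}

For (i) and (ii) see \cite[Thm.~1.1, Sec.~1.1, Sec.~1.2]{EM}. Statement (iii) holds because both sides compute Hartshorne's algebraic de Rham cohomology $H^*_\dR(X)$, see \cite{Bh} and \cite{CHSW}.

\begin{lem}\label{forms.top}
One has $R\Gamma_\cdh(X,\Omega^j)=0$ for $j>\dim X$. If $X$ is a variety of dimension $d$ and $Y\to X$ is a resolution, then
\[
R\Gamma_\cdh(X,\Omega^d)\cong R\Gamma(Y,\Omega^d_Y).
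\]
\end{lem}

\begin{proof}
The cdh-cohomology of $\Omega^j$ depends only on the reduced scheme, and for smooth schemes it agrees with Zariski cohomology \cite{CHW}. For a resolution $Y\to X$ there are closed subschemes $Z\subset X$ and $E\subset Y$ of smaller dimension and a triangle
\[
R\Gamma_\cdh(X,\Omega^j)\to R\Gamma(Y,\Omega^j_Y)\oplus R\Gamma_\cdh(Z,\Omega^j)\to R\Gamma_\cdh(E,\Omega^j).
\]
As $\Omega^1_{k/\Q}=0$, the sheaf $\Omega^j_Y$ vanishes for $j>\dim Y$. The first assertion follows by induction on the dimension. The second follows from the first, applied to $Z$ and $E$.
\end{proof}

For the rest of this section $X$ is a variety of dimension $d$ which is either projective, or affine with $d\ge2$.

\begin{lem}\label{forms.surj}
The map
\[
H^n(X,L\Omega^{<d})\to H^n_\cdh(X,\Omega^{<d})
\]
is surjective for $n=2d-2$. If $X$ is projective, it is surjective for all $n$ and its target is $H^n_\dR(X)/F^d$, where $F$ is the Hodge filtration.
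\end{lem}

\begin{proof}
By Theorem~\ref{forms.known}(iii) the map
\begin{equation}\label{forms.eq}
H^n_\cdh(X,\Omega^\bullet)\to H^n_\cdh(X,\Omega^{<d})
\end{equation}
factors through $H^n(X,L\Omega^{<d})$. So it is enough to show that \eqref{forms.eq} is surjective.

If $X$ is projective, compute both sides on a cdh-hypercover by smooth projective varieties. The Hodge spectral sequence degenerates and induces the Hodge filtration \cite{De}. Hence \eqref{forms.eq} is surjective with kernel $F^d$.

Let $X$ be affine, with projective resolution $\pi:Y\to X$. By Lemma~\ref{forms.top} the cokernel of \eqref{forms.eq} for $n=2d-2$ embeds into
\[
H^{2d-1}_\cdh(X,\Omega^{\ge d})=H^{d-1}(Y,\Omega^d_Y)=H^0(X,R^{d-1}\pi_*\Omega^d_Y).
\]
As $d-1>0$, this group vanishes by the theorem of Grauert and Riemenschneider \cite{GR}.
\end{proof}

Define
\[
\fu(X)=\ker\big[H^{2d-1}(X,\Omega_X^{<d})\to H^{2d-1}_\cdh(X,\Omega^{<d})\big]
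\]
and
\[
R(X)=\ker\big[\CH^d(X)_\Q\xrightarrow{\kappa}\KH_0(X)_\Q\big].
\]

\begin{prop}\label{forms.bound}
There are $\Q$-linear maps
\[
R(X)\hookrightarrow N(X)\twoheadleftarrow\fu(X),
\]
where $N(X)$ is a subspace of $K_0(X)_\Q$. They commute with all automorphisms of the $\Q$-scheme $X$.
\end{prop}

\begin{proof}
Let $N(X)$ be the kernel of $H^{2d}_\mot(X,\Q(d))\to H^{2d}_\A(X,\Q(d))$. The kernel of $\CH^d(X)\to K_0(X)$ is killed by $(d-1)!$, by Levine's Riemann--Roch theorem \cite{Le}. The class of a regular closed point has Adams weight $d$, as one sees in $K$-theory with support in that point \cite{GS}. So Theorem~\ref{forms.known}(i) gives $R(X)\hookrightarrow N(X)$.

By Theorem~\ref{forms.known}(ii) the group $H^{2d-2}(Q_d(X))$ surjects onto $N(X)$. By Lemma~\ref{forms.surj} this group is the kernel of
\[
H^{2d-1}(X,L\Omega^{<d})\to H^{2d-1}_\cdh(X,\Omega^{<d}).
\]
Both $L\Omega^{<d}$ and $\Omega_X^{<d}$ have their cohomology sheaves in degrees at most $d-1$, and in degree $d-1$ both have the cokernel of the differential $\Omega^{d-2}_X\to\Omega_X^{d-1}$. Since $X$ has cohomological dimension at most $d$, we get
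\begin{equation}\label{forms.topiso}
H^{2d-1}(X,L\Omega^{<d})\cong H^{2d-1}(X,\Omega_X^{<d}).
\end{equation}
Hence $H^{2d-2}(Q_d(X))\cong\fu(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}(i)]
On an affine scheme $\Omega_X^{<d}$ has no cohomology in degrees $\ge d$. So $\fu(X)=0$, and $R(X)=0$ by Proposition~\ref{forms.bound}. Finally, $\CH^d(X)$ is torsion free by a theorem of Krishna \cite[Thm.~1.3]{Kr3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{int.graded}]
The ring map $A\to A[t]$ which sends $a\in A_n$ to $at^n$ is a homotopy between the identity and the projection onto $A_0$. Hence
\[
H^{2d}_\A(\Spec A,\Q(d))\cong H^{2d}_\A(\Spec A_0,\Q(d)),
\]
and the right side vanishes because $\dim A_0<d$. The image of $\kappa$ lies in the left side, so $\CH^d(\Spec A)=0$ by Theorem~\ref{main.thm}(i).

In particular the subgroup $F^dK_0(A)$ generated by the regular closed points is zero. For a reduced affine algebra over an algebraically closed field this vanishing implies the two remaining assertions, by Murthy \cite[Sec.~3]{Mu}.
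\end{proof}

\section{The Albanese map}\label{sec.alb}

\noindent
Let $X$ be a projective variety of dimension $d$ with singular locus $Z$ and regular locus $U$. Write $\CH^d(X)^0$ for the classes of degree zero on each irreducible component. A homomorphism from $\CH^d(X)^0$ to the $k$-points of a commutative algebraic group is regular if $x\mapsto[x]-[x_0]$ gives a morphism on each component of $U$, where $x_0$ is a base point of that component. A Cartier curve will be a reduced closed curve $C\subset X$, with no component in $Z$, which is regularly embedded at the points of $C\cap Z$.

We fix $k\subset\CC$ and recall what we need about the Albanese map.

\begin{thm}\label{alb.known}\mbox{}
\begin{itemize}
\item[(i)] There is a universal regular homomorphism
\[
\alb:\CH^d(X)^0\to\Alb(X)(k).
\]
It is surjective, and $\Alb(X)$ is connected of dimension $\dim_kH^{2d-1}(X,\Omega_X^{<d})$.
\item[(ii)] The images of the groups $\Pic^0(C)$, for Cartier curves $C$, generate $\CH^d(X)^0$. The induced maps $\Pic^0(C)\to\Alb(X)$ are morphisms of algebraic groups.
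\item[(iii)] Let $\Alb^u$ be the maximal unipotent subgroup of $\Alb(X)$ and $G=\Alb(X)/\Alb^u$. Then $H_1(G(\CC),\Q)\cong H^{2d-1}(X(\CC),\Q(d))$ as mixed Hodge structures.
\item[(iv)] The group $T(X)=\ker(\alb)$ is torsion free.
\end{itemize}
\end{thm}

Parts (i) and (ii) are in \cite{ESV}. Part (iii) is the description of the universal regular homomorphism to a semi-abelian variety in \cite{BS} and \cite{BVS}. Part (iv) is Roitman's theorem for singular varieties \cite{BS}, \cite{Ma}.

\begin{lem}\label{alb.dim}
One has $\dim_k\fu(X)=\dim\Alb^u$.
\end{lem}

\begin{proof}
By Lemma~\ref{forms.surj} and \eqref{forms.topiso} there is an exact sequence
\[
0\to\fu(X)\to H^{2d-1}(X,\Omega_X^{<d})\to H^{2d-1}_\dR(X)/F^d\to0 .
\]
The middle term has the dimension of $\Alb(X)$ by Theorem~\ref{alb.known}(i). The right term has the dimension of $G$ by Theorem~\ref{alb.known}(iii).
\end{proof}

By Theorem~\ref{alb.known}(ii) we can choose finitely many Cartier curves $C_1,\dots,C_m$ such that
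\begin{equation}\label{alb.P}
P=\Pic^0(C_1)\times\dots\times\Pic^0(C_m)\to\Alb(X)
\end{equation}
is surjective. Note also that $R(X)\subset\CH^d(X)^0_\Q$. Indeed, for a resolution $Y$ the degrees of a cycle are the Euler characteristics of its image in $\KH_0(Y)_\Q=K_0(Y)_\Q$ on the components of $Y$.

\begin{lem}\label{alb.contains}
The subspace $\alb(R(X))$ of $\Alb(X)(k)\otimes\Q$ contains $\Alb^u(k)$.
\end{lem}

\begin{proof}
A quotient of a semi-abelian variety is semi-abelian. So \eqref{alb.P} maps the maximal unipotent subgroup of $P$ onto $\Alb^u$. It remains to see that a line bundle $L$ in the unipotent subgroup of $\Pic^0(C)$, for a Cartier curve $i:C\to X$, gives an element of $R(X)$.

The morphism $i$ has finite Tor-dimension, and the cycle attached to $L$ has class $i_*([L]-[\sO_C])$ in $K_0(X)$. The unipotent subgroup is an affine space, so there is a line bundle on $C\times\A^1$ with fibres $\sO_C$ and $L$ over $0$ and $1$. Its direct image is a perfect complex on $X\times\A^1$. The two restrictions of this complex have the same class in $\KH_0(X)$.
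\end{proof}

\begin{prop}\label{alb.main}
The Albanese map induces an isomorphism
\[
R(X)\xrightarrow{\sim}\Alb^u(k).
\]
\end{prop}

\begin{proof}
Let $F\subset k$ be a number field over which $X$, the curves $C_i$ and the kernel of \eqref{alb.P} are defined. Set $\Delta={\rm Gal}(k/F)$ and $u=\dim\Alb^u$.

The group $\Delta$ acts on the $\Q$-scheme $X$, and hence on the three spaces in Proposition~\ref{forms.bound}. Each element of these spaces has open stabilizer. On $\Q$-vector spaces with such an action, taking $\Delta$-invariants is exact. The action on $\fu(X)$ is $k$-semilinear, so Lemma~\ref{alb.dim} gives
\begin{equation}\label{alb.upper}
\dim_\Q R(X)^\Delta\le\dim_\Q\fu(X)^\Delta\le[F:\Q]\,u .
\end{equation}

The subgroup $T(X)$ is stable under $\Delta$, being the common kernel of all regular homomorphisms. So $\Delta$ acts on $\Alb(X)(k)=\CH^d(X)^0/T(X)$, and the surjection $P(k)\to\Alb(X)(k)$ is equivariant. Thus the action is the one given by the $F$-structure which $\Alb(X)$ inherits from $P$. For this structure $\Alb^u$ is a vector group of dimension $u$ over $F$. By Lemma~\ref{alb.contains} we get
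\[
R(X)^\Delta\twoheadrightarrow\alb(R(X))^\Delta\supset\Alb^u(F),
\]
and the last space has dimension $[F:\Q]\,u$ over $\Q$. In view of \eqref{alb.upper} the surjection is an isomorphism and the inclusion is an equality. Now take the union over all sufficiently large $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}(ii)]
By Proposition~\ref{alb.main} we have $R(X)\cap T(X)_\Q=0$. By Theorem~\ref{alb.known}(iv) the group $T(X)$ injects into $T(X)_\Q$.
\end{proof}

\section{Suslin homology}\label{sec.sus}

\noindent
We keep the notation of Section~\ref{sec.alb} and fix $Y$ and $E=\bigcup_{i\in I}E_i$ as in Theorem~\ref{main.res}, so that $U=Y\setminus E$. For curves $T(X)=0$, so we assume $d\ge2$. Let $H_0^S(U)$ be the Suslin homology of $U$ in degree zero \cite{SV}, and set
\[
B=\CH^d(X)_\Q/R(X)\subset\KH_0(X)_\Q .
\]
By Theorem~\ref{main.thm}(ii) the group $T(X)$ injects into $B$.

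\begin{lem}\label{sus.factor}
The identity on zero-cycles induces a surjection $H_0^S(U)_\Q\to B$.
\end{lem}

\begin{proof}
The relations in $H_0^S(U)$ are the differences of the fibres over $0$ and $1$ of integral closed curves $W\subset U\times\A^1$ which are finite over $\A^1$. Such a curve is flat over $\A^1$, closed in $X\times\A^1$ and contained in the regular locus. So $\sO_W$ is a perfect complex on $X\times\A^1$, and the two fibres have the same class in $\KH_0(X)$.
\end{proof}

We work in Voevodsky's category of motives over $k$ with rational coefficients \cite{MVW}, and write $H_n(M)=\Hom(\Q[n],M)$. Let $M_E$ be the cone of $M(U)\to M(Y)$. There is an exact sequence
\begin{equation}\label{sus.seq}
H_1(M(Y))\to H_1(M_E)\xrightarrow{\partial}H_0^S(U)_\Q\to\CH_0(Y)_\Q .
\end{equation}
For $W$ smooth and projective of dimension $e$, duality gives
\[
H_0(M(W)(r)[r])=\CH^{e+r}(W,r)_\Q .
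\]
This group is a quotient of $\bigoplus_{w\in W(k)}K^{\rm M}_r(k)_\Q$. It equals $SK_1(W)$ for $r=1$. It vanishes for $r\ge2$, since $K_2$ of a number field is torsion \cite{Ga}.

\begin{lem}\label{sus.gysin}
The Gysin morphisms $g_i:M_E\to M(E_i)(1)[2]$ induce an injection
\[
H_1(M_E)\hookrightarrow\bigoplus_{i\in I}SK_1(E_i).
\]
\end{lem}

\begin{proof}
For non-empty $J\subset I$ put $E_J=\bigcap_{j\in J}E_j$ and $r=|J|$. By purity the cone of $M(Y\setminus E_J)\to M(Y)$ is $M(E_J)(r)[2r]$. By Mayer--Vietoris, $M_E$ is the homotopy limit of these cones over all non-empty $J$. So the fibre of $(g_i)_{i\in I}$ is a successive extension of the motives $M(E_J)(r)[r+1]$ with $r\ge2$. For these $H_1$ vanishes, as we have just seen.
\end{proof}

Consider a smooth, connected, projective curve $\Gamma\to Y$ whose image meets $U$, and let $\Gamma^\circ$ be the inverse image of $U$. The cone of $M(\Gamma^\circ)\to M(\Gamma)$ is a sum of copies of $\Q(1)[2]$, one for each $y\in\Gamma\setminus\Gamma^\circ$. So each such point gives a map
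\[
e_y:k^\times\otimes\Q=H_1(\Q(1)[2])\to H_1(M_E).
\]
It has two properties.
\begin{itemize}
\item[(1)] The composite of $e_y$ with $g_i$ and with $SK_1(E_i)\to k^\times\otimes\Q$ is multiplication by $\ord_y(E_i)$. Indeed, $M_E\to M(E_i)(1)[2]\to\Q(1)[2]$ is the class of the divisor $E_i$ with support in $E$.
\item[(2)] Up to a universal sign, $\partial e_y(\lambda)$ is the class of ${\rm div}(f)$, where $f\in k(\Gamma)^\times$ has the value $\lambda$ at $y$ and the value $1$ at the other points of $\Gamma\setminus\Gamma^\circ$. This is the identification of $H_0^S(\Gamma^\circ)$ with the relative Picard group \cite[Thm.~3.1]{SV}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main.res} in case (a)]
By Lemma~\ref{sus.gysin} and the hypothesis, $H_1(M_E)$ injects into $\Q^I\otimes k^\times$. Property (1), applied to curves transversal to the $E_i$, shows that this injection is an isomorphism. Under it
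\begin{equation}\label{sus.ord}
e_y(\lambda)=(\ord_yE_i)_{i\in I}\otimes\lambda .
\end{equation}
Composing $\partial$ with the map of Lemma~\ref{sus.factor} gives
\[
s:\Q^I\otimes k^\times\to B .
\]
By \eqref{sus.seq}, a zero-cycle on $U$ which vanishes in $\CH_0(Y)_\Q$ has its class in the image of $s$.

By Proposition~\ref{alb.main} the Albanese map induces a map $\alpha$ from the degree zero part of $B$ to $G(k)\otimes\Q$. A morphism $\Gamma^\circ\to G$ factors, up to translation, through the generalized Jacobian of $\Gamma$ with reduced modulus. So property (2) shows that
\[
\alpha\circ s=c\otimes{\rm id}\qquad\text{for a linear map }c:\Q^I\to\Hom(\G_m,G)_\Q .
\]
The map $c$ is surjective. Indeed, by \eqref{alb.P} the maximal tori of the groups $\Pic^0(C_i)$ generate the maximal torus of $G$. A line bundle in one of these tori is trivial on the normalization of $C_i$. Hence its cycle vanishes in $\CH_0(Y)$, and its class lies in the image of $s$.

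Let $L\subset\Q^I$ be spanned by the following vectors:
\begin{itemize}
\item $(\Gamma\cdot E_i)_{i\in I}$, for irreducible curves $\Gamma\subset Y$ which meet $U$,
\item $(\deg(E_i/Z'))_{i\in I}$, for the components $Z'$ of $Z$ of dimension $d-1$, where the degree is $0$ if $E_i$ does not dominate $Z'$.
\end{itemize}

\begin{claim}\label{sus.claim}
The map $s$ vanishes on $L\otimes k^\times$, and $L=\ker(c)$.
\end{claim}

\begin{proof}
For a vector of the first kind, apply \eqref{sus.ord} and (2) to the constant function $\lambda$ on the normalization of $\Gamma$.

For a vector of the second kind, take a general complete intersection curve $C\subset X$ and a point $x\in C\cap Z'$. Then $C$ is a Cartier curve. By Bertini's theorem its inverse image in $Y$ is smooth and transversal to $E$, and it has $\deg(E_i/Z')$ points on $E_i$ above $x$. Choose a rational function $f$ on $C$ which is a unit along $C\cap Z$, with value $\lambda$ at $x$ and value $1$ at the other points of $C\cap Z$. Then ${\rm div}(f)=0$ in $\CH^d(X)$. By \eqref{sus.ord} and (2) this is the required relation.

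It follows that $L\subset\ker(c)$. To prove equality we compare dimensions, using the exact sequence of rational mixed Hodge structures
\[
H^{2d-2}(Y)\oplus H^{2d-2}(Z)\to H^{2d-2}(E)\to H^{2d-1}(X)\to H^{2d-1}(Y).
\]
Here $H^{2d-2}(E)=\Q^I$ is of type $(d-1,d-1)$. By semisimplicity, the image of $H^{2d-2}(Y)$ is the image of its Hodge classes. These are spanned by classes of curves, by hard Lefschetz and the theorem on $(1,1)$-classes. The curves can be taken over $k$ and can be moved so as to meet $U$. The image of $H^{2d-2}(Z)$ is spanned by the vectors of the second kind. Hence
\[
\Q^I/L\cong W_{2d-2}H^{2d-1}(X).
\]
By Theorem~\ref{alb.known}(iii) the right side has the dimension of $\Hom(\G_m,G)_\Q$. Since $c$ is surjective, $L=\ker(c)$.
\end{proof}

Now let $z\in T(X)$ vanish in $\CH_0(Y)$. Its image in $B$ is $s(\xi)$ for some $\xi$, and $(c\otimes{\rm id})(\xi)=\alpha(z)=0$. By Claim~\ref{sus.claim} we get $\xi\in L\otimes k^\times$ and $s(\xi)=0$. As $T(X)$ injects into $B$, we conclude that $z=0$.
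\end{proof}

Case (b) rests on the next lemma.

\begin{lem}\label{sus.onto}
Under hypothesis {\rm (b)}, intersection with the $E_i$ defines a surjection
\[
\CH_1(Y)_\Q\to\bigoplus_{i\in I}\CH_0(E_i)_\Q .
\]
\end{lem}

\begin{proof}
Write $\pi:Y\to X$ for the resolution. The decomposition theorem \cite{BBD} gives $R\pi_*\Q[d]={\rm IC}_X\oplus K$ with $K$ supported on $Z$. The restriction of ${\rm IC}_X$ to $Z$ lies in perverse degrees $\le-1$, so it has no cohomology in degrees $\ge\dim Z$. Therefore $H^j(E)=H^{j-d}(Z,K)$ for $j\ge d+\dim Z$, and $H^j(Y)\to H^j(E)$ is surjective in this range.

The range includes $j=2d-3$ and $j=2d-2$. In these two degrees the double locus of $E$ has no cohomology. So
\[
H^j(Y)\to\bigoplus_{i\in I}H^j(E_i)
\]
is surjective for both.

For $j=2d-2$ this shows, as in the proof of Claim~\ref{sus.claim}, that one-cycles on $Y$ realize all rational degrees on the $E_i$. For $j=2d-3$ let $h$ be an ample class on $Y$. By hard Lefschetz the homomorphism
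\[
\Pic^0(Y)\to\prod_{i\in I}\Alb(E_i),\qquad D\mapsto(D\cdot h^{d-2}\cdot E_i)_{i\in I}
\]
is surjective on rational first homology, hence surjective. Since $T(E_i)=0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.res} in case (b)]
A one-cycle $\gamma$ on $Y$ is a morphism $\Q(1)[2]\to M(Y)$, and $\lambda\in k^\times$ is a morphism $\Q[1]\to\Q(1)[2]$. Their composite is an element of $H_1(M(Y))$. Its image in $SK_1(E_i)$ is the product of the zero-cycle $\gamma\cdot E_i$ with $\lambda$. By Lemma~\ref{sus.onto} such images span $\bigoplus_iSK_1(E_i)$.

By Lemma~\ref{sus.gysin} the first map in \eqref{sus.seq} is therefore surjective, and $H_0^S(U)_\Q$ injects into $\CH_0(Y)_\Q$. So an element of $T(X)$ which vanishes in $\CH_0(Y)$ vanishes in $B$, by Lemma~\ref{sus.factor}. Hence it is zero.
\end{proof}

\section{Cycles with modulus}\label{sec.mod}

\noindent
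Let $Y$ be a smooth projective variety of dimension $d$ and $D$ an effective divisor on it. Let $\CH_0(Y|D)$ be the Chow group of zero-cycles with modulus. Write $T(Y|D)$ for the kernel of its Albanese map, which is the universal regular homomorphism on the part of degree zero \cite{BK}.

Binda and Krishna glue two copies of $Y$ along $D$ and obtain a projective variety $S$, whose regular locus consists of two copies of $Y\setminus D$. They prove that the inclusion of the first copy induces a split injection
\[
\CH_0(Y|D)\hookrightarrow\CH^d(S).
\]
They also show that their variant of the Levine--Weibel group agrees with $\CH^d(S)$ in our situation, see \cite{BK} for both statements. By universality the injection maps $T(Y|D)$ into $T(S)$.

\begin{cor}\label{mod.cor}\mbox{}
\begin{itemize}
\item[(i)] The map $T(Y|D)\to H_0^S(Y\setminus D)_\Q$ is injective. In particular $T(Y|D)\to T(Y|D_{\rm red})$ is injective.
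\item[(ii)] If $D_{\rm red}$ has strict normal crossings and $V(D_i)=0$ for all its components $D_i$, then $T(Y|D)\to T(Y)$ is injective.
\end{itemize}
\end{cor}

\begin{proof}
For (i) apply Theorem~\ref{main.thm}(ii) and Lemma~\ref{sus.factor} to $S$. For (ii) apply Theorem~\ref{main.res}(a) to the resolution $Y\amalg Y\to S$.
\end{proof}

For instance, $T(Y|D)=0$ whenever $Y$ is a smooth projective toric variety over $\overline\Q$ and $D$ is any effective divisor supported on the toric boundary.

\begin{appendix}
\section{The smooth and the singular conjecture}\label{sec.equiv}

\noindent
We prove Corollary~\ref{int.equiv}. The implication (ii) $\Rightarrow$ (i) follows from Theorem~\ref{main.res}(a), and the last assertion follows from Theorem~\ref{main.res}(b). The implication (i) $\Rightarrow$ (ii) is a consequence of the following computation.

\begin{prop}
Let $C$ be a smooth, connected, projective curve, and let $N$ be the nodal curve obtained from $\P^1$ by identifying $0$ and $\infty$. If $T(C\times N)=0$, then $V(C)=0$.
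\end{prop}

\begin{proof}
For $c,c'\in C(k)$ and $\lambda\in k^\times$ consider the zero-cycle
\[
z=([c]-[c'])\times([\lambda]-[1])
\]
on $C\times\G_m$. Both $\{c\}\times N$ and $\{c'\}\times N$ are Cartier curves with $\Pic^0=\G_m$. So $\lambda\mapsto\alb(z)$ is a homomorphism $\G_m\to\Alb(C\times N)$, and it varies algebraically with $c$. Homomorphisms from a torus are rigid, and this one is trivial for $c=c'$. Hence $z\in T(C\times N)$, so $z=0$.

Descent for the normalization of $C\times N$ gives an exact sequence
\[
K_1(C\times\P^1)\oplus K_1(C)\to K_1(C)\oplus K_1(C)\to\KH_0(C\times N).
\]
The restrictions from $C\times\P^1$ to $0$ and to $\infty$ agree, so the image of the first map is the diagonal. We obtain an injection $\delta:K_1(C)\to\KH_0(C\times N)$. It is linear over $K_0(C)$, and it sends a constant $\lambda$ to the pullback of $\pm([\lambda]-[1])\in\KH_0(N)$. Thus $\delta$ sends $([c]-[c'])\cdot\lambda$ to the class of $\pm z$, which is zero. These products span $V(C)\subset K_1(C)_\Q$, so $V(C)=0$.
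\end{proof}
\end{appendix}

\end{document}
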